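\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\CAT}{\mathrm{CAT}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\area}{Area}
\DeclareMathOperator{\Hopf}{Hopf}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\PSL}{PSL}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title{Grafting, pleated surfaces, and the Liouville action}
\author{Claude}
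\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a non-elementary action of a closed surface group on a complete
$\CAT(-1)$ space. We show that every Riemann surface arises in exactly
one way by grafting a hyperbolic surface that dominates the action
along a measured lamination that the action realizes. The Fuchsian case
is a theorem of Dumas and Wolf. The grafted metric is the unique
solution of an extremal problem: it has least Liouville action among
the conformal metrics that dominate the simple length spectrum.

As an application we determine the energy of an equivariant harmonic
map from the simple length spectrum, up to the additive constant
$2\pi|\chi|$. This constant is optimal.
\end{abstract}

\maketitle

\section{Introduction}

Harmonic maps and pleated surfaces are the two standard ways of placing
a surface efficiently in a negatively curved space. The harmonic maps
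in a homotopy class are indexed by Teichm\"uller space. In this paper
we show that pleated surfaces, suitably defined, are also indexed by
Teichm\"uller space, and that the correspondence is given by grafting.

Let $S$ be a closed oriented surface of genus at least two, with
Teichm\"uller space $\T(S)$ and space of measured laminations $\ML(S)$.
Let $\sS$ be the set of isotopy classes of essential simple closed
curves. Given $X\in\T(S)$ and a weighted multicurve
$\lambda=\sum t_i\gamma_i$, cut the hyperbolic surface $X$ along each
geodesic $\gamma_i$ and insert a flat cylinder of height $t_i$. The
result is a Riemann surface $\gr_\lambda X$ with a distinguished
conformal metric, the \emph{Thurston metric}, and a complex projective
structure $\Gr_\lambda X$. Thurston extended the construction to all
measured laminations and showed that every projective structure equals
$\Gr_\lambda X$ for a unique pair $(\lambda,X)$; see \cite{KT,D2}.

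Two theorems describe how the conformal structure depends on this pair.
Scannell and Wolf \cite{SW} proved that $X\mapsto\gr_\lambda X$ is a
homeomorphism of $\T(S)$ for each $\lambda$. Dumas and Wolf \cite{DW}
proved that $\lambda\mapsto\gr_\lambda X$ is a homeomorphism
$\ML(S)\to\T(S)$ for each $X$. The second is an analogue of
Teichm\"uller's theorem: any two surfaces are joined by a unique
grafting. Both are proved by local injectivity and properness, so the
proofs do not characterize the grafting that joins two given surfaces.
We supply such a characterization, and we use it to replace the
starting surface by an arbitrary action of $\pi_1S$ in curvature at
most $-1$.

\subsection*{Results on grafting.}
Throughout, $M$ is a complete $\CAT(-1)$ space, not necessarily locally
compact, and $\rho$ is an isometric action of $\pi_1S$ on $M$. We write
$\ell(\gamma,\rho)$ for the translation length of $\rho(\gamma)$. We
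always assume that $\rho$ is non-elementary in the following weak
sense: \emph{some translation length is positive, and no point of
$\partial_\infty M$ is fixed by the whole group}. The action need not
be discrete or faithful.

A hyperbolic surface $X\in\T(S)$ \emph{dominates} $\rho$ if there is an
equivariant $1$-Lipschitz map $F:\widetilde X\to M$. We call
$(\lambda,X)$ a \emph{pleated pair} for $\rho$ if, in addition, $F$
embeds each lifted leaf of $\lambda$ isometrically. Here $\lambda=0$ is
allowed, and nothing more is required of $F$ between the leaves. Let
\[
\sD(\rho)\subset\T(S),\qquad \sN(\rho)\subset\ML(S)\times\T(S)
\]
be the sets of dominating surfaces and of pleated pairs. For example, a
pleated surface in a hyperbolic $3$-manifold, together with any
transverse measure on its pleating locus, gives a pleated pair. The
central result of the paper is

\begin{thm}\label{thm:main}
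The grafting map $\gr:\sN(\rho)\to\T(S)$ is a homeomorphism. In
particular, every $Y\in\T(S)$ equals $\gr_\lambda X$ for exactly one
pleated pair $(\lambda,X)$.
\end{thm}

If $\rho$ is the Fuchsian action uniformizing $X_0$, then
$\sN(\rho)=\ML(S)\times\{X_0\}$ and this is the homeomorphism of Dumas
and Wolf. The theorem applies equally to non-elementary representations
into $\PSL_2(\C)$ or any other rank one group, to actions on
$\R$-trees, and to metrics of variable curvature at most $-1$ on $S$.
In general $\sD(\rho)$ may have interior, and the laminations available
at a point of $\sD(\rho)$ change discontinuously with that point. The
curvature bound cannot be weakened: if the metric of $\HH^2$ is scaled
up, no hyperbolic surface dominates a Fuchsian action on it.

The pair in Theorem \ref{thm:main} solves an extremal problem. Let
$g_Y$ be the hyperbolic metric of $Y$. By a \emph{conformal metric} on
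$Y$ we mean $g=e^{2u}g_Y$ with $u\in C^0(Y)\cap W^{1,2}(Y)$. Its
\emph{Liouville action} is
\[
\sL(g)=\int_Y\bigl(|\nabla u|^2+e^{2u}-1-2u\bigr)\,dA_Y .
\]
We measure the distance from $g$ to $g'=e^{2u'}g_Y$ by
\[
D(g,g')^2=\int_Y\bigl(|\nabla u-\nabla u'|^2+(e^u-e^{u'})^2\bigr)\,dA_Y .
\]
Let $\ell(\gamma,g)$ be the infimum of the $g$-lengths of the loops
freely homotopic to $\gamma$. We say that $g$ \emph{dominates} $\rho$
if $\ell(\gamma,g)\ge\ell(\gamma,\rho)$ for all $\gamma\in\sS$.

\begin{thm}\label{thm:extremal}
Let $Z=(\lambda,X)$ be a pleated pair for $\rho$, and let $g_Z$ be the
Thurston metric on $Y=\gr_\lambda X$. Then $g_Z$ dominates $\rho$, and
every conformal metric $g$ on $Y$ that dominates $\rho$ satisfies
\[
\sL(g)\ \ge\ \sL(g_Z)+D(g,g_Z)^2 .
\]
Thus $g_Z$ is the unique dominating metric of least action.
\end{thm}

To our knowledge this is new even for Fuchsian actions, where it
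inverts both classical grafting maps. Put
\begin{equation}\label{eq:Phi}
\Phi_Y(X)=\inf\{\sL(g)\ :\ \ell(\gamma,g)\ge\ell(\gamma,X)
\text{ for all }\gamma\in\sS\},
\end{equation}
where $g$ ranges over the conformal metrics on $Y$. Write
$\ell_\lambda$ for the hyperbolic length function
$X\mapsto\ell(\lambda,X)$.

\begin{cor}\label{cor:convex}
The function $\Phi_Y$ on $\T(S)$ is proper, $C^1$, and strictly convex
along Weil--Petersson geodesics. The following are equivalent:
\begin{enumerate}
\item $\gr_\lambda X=Y$;
\item $d\Phi_Y=2\,d\ell_\lambda$ at $X$;
\item $X$ minimizes $\Phi_Y-2\ell_\lambda$.
\end{enumerate}
\end{cor}

A projective structure is a pleated pair for its own holonomy. Hence it
can be recovered from $Y$ and the real lengths of simple curves, by
minimizing the action. This strengthens Poincar\'e's theorem that a
projective structure on $Y$ is determined by its holonomy.

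\begin{cor}\label{cor:holonomy}
Let $Z,Z'$ be projective structures on $Y$ with holonomies
$\rho,\rho'$. If $\ell(\gamma,\rho')\le\ell(\gamma,\rho)$ for all
$\gamma\in\sS$, then $\sL(g_{Z'})\le\sL(g_Z)$, with equality only if
$Z=Z'$. In particular, $Z=Z'$ if the two simple length spectra agree.
\end{cor}

Theorem \ref{thm:main} also shows that $\sD(\rho)$ is a deformation
retract of $\T(S)$, with complement a disjoint union of grafting rays
(Corollary \ref{cor:retract}). That $\sD(\rho)$ is nonempty is due to
Gu\'eritaud--Kassel--Wolff \cite{GKW} for $\HH^2$, to Deroin--Tholozan
\cite{DT} for manifolds, and to Martin-Baillon \cite{MB} for
$\CAT(-1)$ spaces. Tholozan \cite{Tho} parameterized the strictly
dominating surfaces for manifold targets. In another direction, Dular
and Schlenker have recently shown that a quasi-Fuchsian manifold is
determined by the metric on the boundary of its convex core
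\cite{DS2}, and, unless it is Fuchsian, by the bending lamination
\cite{DS1}. Those theorems follow two distinguished pleated surfaces
as the group varies. Ours describes all pleated pairs for a fixed
action.

\subsection*{Methods.}
The model for Theorem \ref{thm:main} is the nearest point projection
onto a closed convex set in Euclidean space, which writes each point
uniquely as a point of the set plus an outward normal vector. Here the
set is $\sD(\rho)$, the normal vectors at $X$ are the laminations
$\lambda$ with $(\lambda,X)\in\sN(\rho)$, addition is grafting, and
$\Phi_Y$ replaces the squared distance to $Y$.

Neither $\sD(\rho)$ nor the constraint on $u$ in Theorem
\ref{thm:extremal} has an evident convexity. The substitute is a global
inequality for the Liouville action, Theorem \ref{thm:inequality}. It
is a length-area argument in the style of Beurling's criterion for
extremal metrics \cite[Ch.~4]{A}, in which the Liouville equation
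cancels the linear term outside the flat cylinders. The first-order
relation between grafting and the Liouville action, in the guise of
renormalized volume, goes back to Krasnov and Schlenker \cite{KrS}.

Existence is proved by Lagrange multipliers. The multiplier is a
lamination because maximally stretched geodesics cannot cross. This
principle is due to Thurston \cite{Th} and Gu\'eritaud--Kassel
\cite{GK}, and we adapt the argument of the latter to $\CAT(-1)$
targets. We use the theorems of \cite{SW,DW} as input. We do not
address the differentiability properties of the map in Theorem
\ref{thm:main}.

\subsection*{Harmonic maps.}
In the last section we compare the pleated pair attached to $Y$ with
the harmonic map from $Y$. Let $\sE(\rho,Y)$ be the least energy of an
equivariant map $\widetilde Y\to M$. Let $q_\mu$ be the holomorphic
quadratic differential on $Y$ with horizontal foliation $\mu$, so that
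its $L^1$ norm $\|q_\mu\|$ is the extremal length $E(\mu,Y)$. Put
\[
\sigma(\rho,Y)=\sup_\mu\frac{\ell(\mu,\rho)^2}{E(\mu,Y)},
\qquad A=2\pi|\chi(S)|,
\]
where $\mu$ ranges over nonzero weighted multicurves.

\begin{thm}\label{thm:energy}
For every $\rho$ and $Y$,
\[
\tfrac12\sigma(\rho,Y)\ \le\ \sE(\rho,Y)\ \le\ \tfrac12\sigma(\rho,Y)+A,
\]
and the constant $A$ is optimal in every genus. If
$h:\widetilde Y\to M$ is an equivariant harmonic map and $(\lambda,X)$
is the pleated pair with $\gr_\lambda X=Y$, then
\[
\|4\Hopf(h)-q_\lambda\|\ \le\ 2A+2\sqrt{2A\,\|q_\lambda\|}.
\]
\end{thm}

Minsky proved the energy estimate, with an unspecified constant, for
maps between hyperbolic surfaces \cite{M1}. He studied its analogue for
hyperbolic $3$-manifolds in \cite{M2}, where pleated surfaces appear as
limits of harmonic maps. Theorem \ref{thm:energy} gives the sharp
constant, for all actions at once. Its deduction from Theorem
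\ref{thm:main} follows the arguments of Tanigawa \cite{Ta} and Dumas
\cite{D1} for Fuchsian targets.

\subsection*{Organization of the paper.}\

\smallskip\noindent\textbf{\S\ref{sec:action}} reviews the Thurston
metric, proves the inequality for the Liouville action, and computes
the derivative of $\Phi_Y$.

\smallskip\noindent\textbf{\S\ref{sec:stretch}} treats lengths of
laminations and optimal Lipschitz maps for $\CAT(-1)$ actions.

\smallskip\noindent\textbf{\S\ref{sec:proof}} contains the proofs of
Theorems \ref{thm:main} and \ref{thm:extremal}.

\smallskip\noindent\textbf{\S\ref{sec:applications}} derives the
corollaries.

\smallskip\noindent\textbf{\S\ref{sec:energy}} contains the proof of
Theorem \ref{thm:energy}.

\section{Grafting and the Liouville action}\label{sec:action}

We first state the results on grafting and length functions that will
be used. Lengths of weighted multicurves are always defined by
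linearity, and $0$ counts as a weighted multicurve.

\subsection*{Grafting and length.}
The map $\gr:\ML(S)\times\T(S)\to\T(S)$ is continuous. Thurston's
theorem identifies its fiber
\[
P(Y)=\{(\lambda,X):\gr_\lambda X=Y\}
\]
homeomorphically with the space of projective structures on $Y$.

\begin{thm}[{Scannell--Wolf, Dumas--Wolf \cite[Cor.~1.3]{DW}}]
\label{thm:DW}
The projections of $P(Y)$ to $\ML(S)$ and to $\T(S)$ are
homeomorphisms.
\end{thm}

In particular, if $Z=(\lambda,X)\in P(Y)$ and $\gamma_n\to\lambda$ are
weighted multicurves, then there are points
$Z_n=(\gamma_n,X_n)\in P(Y)$ converging to $Z$.

\begin{thm}[{Kerckhoff \cite{K2}, Thurston \cite[\S5]{Th}}]
\label{thm:length}
Each $\ell_\lambda$ is real-analytic on $\T(S)$, and both
$\ell_\lambda(X)$ and $(d\ell_\lambda)_X$ are continuous in
$(\lambda,X)$. For each $X$, the map
$\lambda\mapsto(d\ell_\lambda)_X$ is a homeomorphism
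$\ML(S)\to T_X^*\T(S)$.
\end{thm}

\subsection*{The Thurston metric.}
Identify $\widetilde Y$ with the unit disk $\DD$, and let $f$ be a
developing map of $Z\in P(Y)$. The Thurston metric $g_Z=e^{2u_Z}g_Y$
has density
\[
\inf\bigl\{\,2/|j'(0)|\ :\ j:\DD\to\DD\text{ holomorphic},\ j(0)=z,\
f\circ j\text{ M\"obius}\,\bigr\}
\]
at $z\in\DD$. When $\lambda$ is a weighted multicurve, this is the
metric described in the introduction \cite{KP,Ta}. In that case $u_Z$
is $C^{1,1}$. The surface is the union of a hyperbolic part $Y_{-1}$
and the flat cylinders $Y_0$, and the curvature equation reads
\begin{equation}\label{eq:liouville}
\Delta u_Z=e^{2u_Z}\mathbf 1_{Y_{-1}}-1 .
\end{equation}
Collapsing the cylinders defines a $1$-Lipschitz map $(Y,g_Z)\to X$
compatible with the markings.

\begin{lem}\label{lem:continuity}
The map $Z\mapsto u_Z$ is continuous from $P(Y)$ to
$C^0(Y)\cap W^{1,2}(Y)$. For $Z=(\lambda,X)\in P(Y)$ and
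$\gamma\in\sS$,
\begin{equation}\label{eq:basic}
\area(g_Z)=A+\ell(\lambda,X),\qquad \ell(\gamma,g_Z)\ge\ell(\gamma,X).
\end{equation}
\end{lem}

\begin{proof}
Continuity in $C^0$ is well known \cite{KP,D2}; we recall the reason.
The density is lower semicontinuous in $(Z,z)$ because the maps $j$
form a normal family, and a nonconstant limit of M\"obius maps is
M\"obius. It is upper semicontinuous because $f$ is injective on
$j(\DD)$, so that nearby developing maps can be inverted on any
slightly smaller round disk.

By \eqref{eq:liouville} and the density of multicurves,
$|\Delta u_Z|\le1+\max e^{2u_Z}$ as distributions, for every $Z$.
Integration by parts gives
$\|\nabla(u_Z-u_{Z'})\|_2^2\le C\|u_Z-u_{Z'}\|_\infty$, with $C$
locally bounded. This proves continuity in $W^{1,2}$. The relations
\eqref{eq:basic} are clear for multicurves and pass to limits.
\end{proof}

\begin{lem}\label{lem:compact}
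A set of pairs $Z=(\lambda,X)$ is relatively compact in
$\ML(S)\times\T(S)$ if, on this set, $\sL(g_Z)$ is bounded and
$\gr_\lambda X$ stays in a compact set.
\end{lem}

\begin{proof}
For real $s$ we have
\begin{equation}\label{eq:elementary}
e^{2s}-1-2s=(e^s-1)^2+2(e^s-1-s)\ge(e^s-1)^2 .
\end{equation}
Hence $\area(g_Z)^{1/2}\le A^{1/2}+\sL(g_Z)^{1/2}$ is bounded. By
\eqref{eq:basic} and the definition of extremal length,
\[
\ell(\gamma,X)^2\le\area(g_Z)\,E(\gamma,\gr_\lambda X).
\]
Applying this to finitely many curves that fill $S$ confines $X$ to a
compact set. Since $\ell(\lambda,X)\le\area(g_Z)$, the lamination
$\lambda$ is then confined to a compact set as well.
\end{proof}

\subsection*{The main inequality.}
The next theorem says that $g_Z$ minimizes
$\sL(g)-2\ell(\lambda,g)$ among all conformal metrics.

\begin{thm}\label{thm:inequality}
Let $Z=(\lambda,X)\in P(Y)$, and let $\gamma_n\to\lambda$ be weighted
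multicurves. Every conformal metric $g$ on $Y$ satisfies
\[
\sL(g)-\sL(g_Z)\ \ge\ D(g,g_Z)^2
+2\Bigl(\limsup_{n\to\infty}\ell(\gamma_n,g)-\ell(\lambda,X)\Bigr).
\]
\end{thm}

\begin{proof}
Suppose first that $\lambda=\sum t_i\alpha_i$ is a weighted multicurve
and that $\gamma_n=\lambda$. Write $g=e^{2\phi}g_Z$, and let $dA_Z$ be
the area form of $g_Z$. Expanding the action, integrating the cross
term by parts, and using \eqref{eq:liouville}, we find
\begin{align*}
\sL(g)-\sL(g_Z)
&=\int_Y\bigl(|\nabla\phi|^2-2\phi\,\Delta u_Z
 +e^{2u_Z}(e^{2\phi}-1)-2\phi\bigr)\,dA_Y\\
&=\int_Y|\nabla\phi|^2dA_Y
 +\int_{Y_{-1}}(e^{2\phi}-1-2\phi)\,dA_Z
 +\int_{Y_0}(e^{2\phi}-1)\,dA_Z .
\end{align*}
On $Y_{-1}$ apply \eqref{eq:elementary}. On $Y_0$ write
$e^{2\phi}-1=(e^\phi-1)^2+2(e^\phi-1)$. This gives
\[
\sL(g)-\sL(g_Z)\ge D(g,g_Z)^2+2\int_{Y_0}(e^\phi-1)\,dA_Z .
\]
The $i$th cylinder is $\alpha_i\times[0,t_i]$, and each of its
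horizontal circles has $g$-length at least $\ell(\alpha_i,g)$.
Therefore
\begin{equation}\label{eq:cylinders}
\int_{Y_0}e^\phi\,dA_Z\ge\ell(\lambda,g),\qquad
\int_{Y_0}dA_Z=\ell(\lambda,X),
\end{equation}
which proves the inequality in this case.

In general, apply this case to $Z_n=(\gamma_n,X_n)\in P(Y)$ and pass to
the limit using Lemma \ref{lem:continuity}.
\end{proof}

\subsection*{The potential.}
Fix $Y$. By Theorem \ref{thm:DW}, each $X\in\T(S)$ belongs to a unique
pair $Z(X)=(\lambda(X),X)\in P(Y)$, which depends continuously on $X$.
Set
\[
\Phi(X)=\sL(g_{Z(X)}).
\]
If $\ell(\gamma,g)\ge\ell(\gamma,X)$ for all $\gamma\in\sS$, then
Theorem \ref{thm:inequality} gives $\sL(g)\ge\Phi(X)$. The metric
$g_{Z(X)}$ satisfies this constraint by \eqref{eq:basic}. So $\Phi$ is
the function $\Phi_Y$ of \eqref{eq:Phi}.

\begin{lem}\label{lem:potential}
The function $\Phi$ is proper and $C^1$, with
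$d\Phi_X=2(d\ell_{\lambda(X)})_X$. If $(\lambda,X)\in P(Y)$ and
$X'\ne X$, then
\begin{equation}\label{eq:support}
\Phi(X')-\Phi(X)>2\bigl(\ell(\lambda,X')-\ell(\lambda,X)\bigr).
\end{equation}
\end{lem}

\begin{proof}
Continuity and properness follow from Lemmas \ref{lem:continuity} and
\ref{lem:compact}. Let $\lambda=\lambda(X)$ and
$\lambda'=\lambda(X')$. Apply Theorem \ref{thm:inequality} with
$g=g_{Z(X')}$ and use \eqref{eq:basic}. Then do the same with $X$ and
$X'$ exchanged. We obtain
\[
2\bigl(\ell_\lambda(X')-\ell_\lambda(X)\bigr)\ \le\ \Phi(X')-\Phi(X)\
\le\ 2\bigl(\ell_{\lambda'}(X')-\ell_{\lambda'}(X)\bigr).
\]
As $X'\to X$ we have $\lambda'\to\lambda$. By Theorem \ref{thm:length},
both outer terms equal $2(d\ell_\lambda)_X(X'-X)+o(|X'-X|)$ in a chart.
This gives the formula for $d\Phi$, which is continuous.

The left inequality says that $X$ minimizes $\Phi-2\ell_\lambda$. If
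$X'$ is also a minimizer, then $d\ell_{\lambda'}=d\ell_\lambda$ at
$X'$. So $\lambda'=\lambda$ by Theorem \ref{thm:length}, and $X'=X$ by
Theorem \ref{thm:DW}. This proves \eqref{eq:support}.
\end{proof}

\section{Stretching}\label{sec:stretch}

This section identifies the normal cones of the sets on which we will
minimize $\Phi$. The results are known for $M=\HH^n$ \cite{Th,GK}, and
we give proofs for general $M$. We refer to \cite{BH} for $\CAT(-1)$
geometry.

\subsection*{Optimal maps.}
Equivariant Lipschitz maps $\widetilde X\to M$ exist, as one sees by
coning over a triangulation. Let $L(X)$ be the infimum of their
Lipschitz constants. We call an equivariant $L(X)$-Lipschitz map
\emph{optimal}.

\begin{lem}\label{lem:optimal}
Optimal maps exist.
\end{lem}

\begin{proof}
Let $F_n$ be equivariant maps with Lipschitz constants tending to
$L(X)$, and fix $x_0\in\widetilde X$. Each group element moves the
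points $F_n(x_0)$ a bounded distance. Applying this to an element of
positive translation length, we see that these points stay a bounded
distance from its axis. If they were unbounded, a subsequence would
converge to an endpoint of the axis, and that endpoint would be fixed
by the whole group. So they are bounded.

The maps $F_n$ therefore define an equivariant $L(X)$-Lipschitz map
into an ultrapower $M^\omega$. This is a $\CAT(0)$ space containing $M$
as a complete, convex, invariant subspace. Compose with the nearest
point projection to $M$, which is equivariant and $1$-Lipschitz.
\end{proof}

\subsection*{Lengths of laminations.}
Fix $X$ and an equivariant Lipschitz map $F:\widetilde X\to M$. For
$v\in T^1X$ and $t>0$, lift the geodesic segment of length $t$ with
initial vector $v$, and let $d_t(v)$ be the distance between the
$F$-images of its endpoints. The functions $d_t$ are continuous and
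subadditive along the geodesic flow.

A measured lamination $\lambda$ determines a measure $m_\lambda$ on
$T^1X$ that is invariant under the flow and under reversal. It has mass
$\ell(\lambda,X)$, its support is the set of unit vectors tangent to
$\lambda$, and it depends continuously on $\lambda$ \cite{B}. Define
\begin{equation}\label{eq:length}
\ell(\lambda,\rho)=\lim_{t\to\infty}\frac1t\int d_t\,dm_\lambda
=\inf_{t>0}\frac1t\int d_t\,dm_\lambda .
\end{equation}
On $\sS$ this is the translation length. It is homogeneous, and it is
additive on the transverse measures of a fixed geodesic lamination.
Being an infimum of continuous functions, it is \emph{upper
semicontinuous} on $\ML(S)$. We will not need continuity.

The definition is independent of $X$ and $F$. To see this we may assume
that $\lambda$ is ergodic, since every transverse measure is a finite
sum of ergodic ones. By Kingman's theorem, a segment of length $t$ of a
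typical leaf has endpoints whose images are
$(\ell(\lambda,\rho)/\ell(\lambda,X)+o(1))t$ apart. By Birkhoff's
theorem, the corresponding segment on another surface $X'$ has length
$(\ell(\lambda,X')/\ell(\lambda,X)+o(1))t$. Any two continuous
equivariant maps $\widetilde S\to M$ are a bounded distance apart, so
$X'$ yields the same value.

We say that $F$ \emph{stretches a geodesic by $c$} if it multiplies all
distances along that geodesic by exactly $c$.

\begin{lem}\label{lem:realize}
If $F:\widetilde X\to M$ is equivariant and $c$-Lipschitz, then
$\ell(\lambda,\rho)\le c\,\ell(\lambda,X)$. Equality holds if and only
if $F$ stretches every lifted leaf of $\lambda$ by $c$. In that case
there are weighted multicurves $\gamma_n\to\lambda$ with
$\ell(\gamma_n,\rho)\to c\,\ell(\lambda,X)$.
\end{lem}

\begin{proof}
We have $d_t\le ct$. By \eqref{eq:length}, equality holds exactly when
$d_t=ct$ on the support of $m_\lambda$ for all $t$.

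Assume this, with $\lambda\neq0$. Take thinner and thinner train track
neighborhoods of the support of $\lambda$, and approximate the weights
of $\lambda$ by rational ones \cite{PH}. This gives weighted
multicurves $\gamma_n\to\lambda$ whose unit tangent vectors eventually
lie in any given neighborhood of the support of $m_\lambda$.

Let $\delta$ be a constant for Gromov's four point condition in $M$.
Fix $t$ with $a=ct-1-2\delta>0$. For large $n$ we have
$d_{2t}\ge2ct-1$ along $\gamma_n$. Let $p_0,p_1,\dots$ be the
$F$-images of points spaced $t$ apart on a lifted component of
$\gamma_n$, and put $r_k=d(p_0,p_k)$. The four point condition for
$p_0,p_{k-1},p_k,p_{k+1}$ gives
\[
r_k+2ct-1\le\max(r_{k-1},r_{k+1})+ct+2\delta .
\]
By induction $r_{k+1}\ge r_k+a$ for $k\ge1$. Hence
\[
(a/t)\,\ell(\gamma_n,X)\le\ell(\gamma_n,\rho)\le c\,\ell(\gamma_n,X)
\]
for large $n$. Let $n\to\infty$ and then $t\to\infty$.
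\end{proof}

\subsection*{The stretch lamination.}
We use the following case of the generalized Kirszbraun theorem.

\begin{thm}[{Lang--Schroeder \cite[Thm.~A]{LS}}]\label{thm:LS}
For $c\ge1$, every $c$-Lipschitz map from a subset of $\HH^2$ to $M$
extends to a $c$-Lipschitz map $\HH^2\to M$.
\end{thm}

\begin{thm}\label{thm:stretch}
Suppose that $L=L(X)>1$, and let $F$ be optimal. The complete geodesics
that $F$ stretches by $L$ project to a nonempty geodesic lamination on
$X$.
\end{thm}

\begin{proof}
In this proof, ``stretched'' means stretched by $L$. Let
$\ch(r,\theta)$ be the length of a chord subtending the angle
$\theta\in[0,\pi]$ in a hyperbolic circle of radius $r$, so that
\[
\sinh\bigl(\tfrac12\ch(r,\theta)\bigr)=\sinh r\,\sin(\theta/2).
\]
Since $\sinh(Ls)/\sinh s$ is strictly increasing for $s>0$,
\begin{equation}\label{eq:chord}
L\ch(r,\theta)<\ch(Lr,\theta)\qquad(0<\theta<\pi).
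\end{equation}
As $\theta\to0$, the ratio of the two sides tends to
$L\sinh r/\sinh(Lr)<1$.

\emph{Step 1: Two segments stretched by one optimal map cannot cross.}
Suppose that they cross at an interior point $x$, at angle $\theta$.
Choose $y_+,y_-$ on the first segment, on opposite sides of $x$, and
$y$ on the second, all at the same distance from $x$. By
\eqref{eq:chord}, the hyperbolic comparison angles at the image of $x$
between the images of $y$ and $y_\pm$ are less than $\theta$ and
$\pi-\theta$. The same then holds for the Alexandrov angles. But the
angle between the images of $y_+$ and $y_-$ is $\pi$. This contradicts
the triangle inequality for angles.

So the complete geodesics stretched by $F$ form a closed invariant
family without crossings. It remains to find one. Fix $r$ smaller than
the injectivity radius of $X$, and let $B_x$ be the closed disk of
radius $r$ about $x\in\widetilde X$.

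\emph{Step 2: If an optimal map $G$ stretches no diameter of $B_x$,
then some optimal map is constant near $x$.}
For distinct $y,y'\in\partial B_x$ subtending the angle $\theta$, the
ratio $d(G(y),G(y'))/\ch(Lr,\theta)$ is less than $1$. This follows
from \eqref{eq:chord} if $\theta<\pi$, and from the hypothesis if
$\theta=\pi$. The ratio is also bounded away from $1$ as $\theta\to0$.
By compactness there is $R\in(0,Lr)$ such that
\[
d(G(y),G(y'))\le\ch(R,\theta)\qquad\text{for all }y,y'\in\partial B_x .
\]
Thus $G|_{\partial B_x}$ may be viewed as a $1$-Lipschitz map on a
circle of radius $R$ in $\HH^2$. Extending it to the center by Theorem
\ref{thm:LS}, we get a point $p\in M$ within $R$ of every point of
$G(\partial B_x)$.

The map equal to $G$ on $\partial B_x$, and to $p$ on the disk of
radius $r-R/L$ about $x$, is $L$-Lipschitz. Extend it over $B_x$ by
Theorem \ref{thm:LS}, and substitute it equivariantly for $G$ on the
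disjoint translates of $B_x$. The result is optimal and constant near
$x$.

\emph{Step 3: Averaging.}
The pointwise midpoint $H$ of two optimal maps $G_1,G_2$ is equivariant
and satisfies
\begin{equation}\label{eq:midpoint}
d(H(y),H(y'))\le\tfrac12d(G_1(y),G_1(y'))+\tfrac12d(G_2(y),G_2(y')).
\end{equation}
So $H$ is optimal, and it stretches a segment only if both $G_1$ and
$G_2$ do.

Let $Q$ be the set of points near which no optimal map is constant. If
$Q$ were empty, there would be optimal maps $G_1,\dots,G_k$ such that
one of them is constant near any given point. Iterating
\eqref{eq:midpoint} would give an equivariant map that is locally, and
hence globally, $(1-2^{-k})L$-Lipschitz. So $Q\ne\emptyset$.

Let $x\in Q$. By Steps 1 and 2, each optimal map stretches exactly one
diameter of $B_x$. By \eqref{eq:midpoint}, it is the same diameter
$I_x$ for all of them. Every interior point $x'$ of $I_x$ therefore
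lies in $Q$, and $I_{x'}$ is collinear with $I_x$ by Step 1.
Continuing in both directions, we find that $F$ locally stretches the
complete geodesic through $I_x$. Local geodesics in $M$ are geodesics,
so $F$ stretches it globally.
\end{proof}

For $c\ge1$ let $\sD_c=\{X\in\T(S):L(X)\le c\}$. By Lemma
\ref{lem:optimal}, $\sD_1=\sD(\rho)$.

\begin{cor}\label{cor:normal}
For $c\ge1$ the following are equivalent:
\begin{enumerate}
\item $X\in\sD_c$;
\item $\ell(\mu,\rho)\le c\,\ell(\mu,X)$ for all $\mu\in\ML(S)$;
\item $\ell(\gamma,\rho)\le c\,\ell(\gamma,X)$ for all $\gamma\in\sS$.
\end{enumerate}
In particular $\sD_c$ is closed. If $c>1$ and $X\in\sD_c$, then
\[
C_c(X)=\{\mu\in\ML(S):\ell(\mu,\rho)=c\,\ell(\mu,X)\}
\]
is the cone of all transverse measures supported in a single, possibly
empty, geodesic lamination.
\end{cor}

\begin{proof}
Lemmas \ref{lem:optimal} and \ref{lem:realize} give
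$(1)\Rightarrow(2)$, and $(2)\Rightarrow(3)$ is trivial. If $L(X)>c$,
the lamination of Theorem \ref{thm:stretch} carries a nonzero
transverse measure, as does every nonempty geodesic lamination on a
closed surface. Some component of one of the multicurves given by Lemma
\ref{lem:realize} then violates (3).

If $L(X)<c$, then $C_c(X)=\{0\}$. If $L(X)=c>1$, Lemma
\ref{lem:realize} identifies $C_c(X)$ with the measures supported in
the lamination of Theorem \ref{thm:stretch}.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

By Lemma \ref{lem:realize},
\begin{equation}\label{eq:N}
\sN(\rho)=\{(\lambda,X)\ :\ X\in\sD(\rho),\ \
\ell(\lambda,\rho)\ge\ell(\lambda,X)\}.
\end{equation}
This set is closed, since $\ell(\cdot,\rho)$ is upper semicontinuous.
We begin with the extremal property.

\begin{proof}[Proof of Theorem \ref{thm:extremal}]
For $\gamma\in\sS$ we have
$\ell(\gamma,g_Z)\ge\ell(\gamma,X)\ge\ell(\gamma,\rho)$, so $g_Z$
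dominates $\rho$. Let $\gamma_n\to\lambda$ be the multicurves of Lemma
\ref{lem:realize}, with $c=1$. If $g$ dominates $\rho$, then
\[
\limsup\ell(\gamma_n,g)\ge\lim\ell(\gamma_n,\rho)=\ell(\lambda,X).
\]
Now apply Theorem \ref{thm:inequality}.
\end{proof}

Uniqueness of the pleated pair comes from the potential $\Phi=\Phi_Y$.

\begin{lem}\label{lem:unique}
If $(\lambda,X)\in\sN(\rho)\cap P(Y)$, then $X$ is the unique minimizer
of $\Phi$ on $\sD(\rho)$. In particular $\sN(\rho)\cap P(Y)$ has at
most one point.
\end{lem}

\begin{proof}
For $X'\in\sD(\rho)$ we have
$\ell(\lambda,X')\ge\ell(\lambda,\rho)=\ell(\lambda,X)$. So
\eqref{eq:support} gives $\Phi(X')>\Phi(X)$ whenever $X'\ne X$. By
Theorem \ref{thm:DW}, $X$ and $Y$ determine $\lambda$.
\end{proof}

For existence we would like to minimize $\Phi$ on $\sD(\rho)$. However,
the laminations realized by a $1$-Lipschitz map can cross, as they do
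for a Fuchsian action. We therefore work first on $\sD_c$ with $c>1$.

\begin{lem}\label{lem:lagrange}
Suppose that $c>1$ and $\sD_c\ne\emptyset$. Then there is
$(\lambda,X)\in P(Y)$ with $X\in\sD_c$ and $\lambda\in C_c(X)$.
Moreover $\sD_{c'}\ne\emptyset$ for some $c'\in(1,c)$.
\end{lem}

\begin{proof}
Since $\Phi$ is proper and nonnegative, it has a minimum on $\sD_c$, at
some point $X$. Let $C=C_c(X)$, and let
$\Sigma=\{\mu:\ell(\mu,X)=1\}$, a compact subset of $\ML(S)$. By
Corollary \ref{cor:normal}, the elements of $C$ can be added, and
$\ell_\mu$ is additive in $\mu\in C$. By Theorem \ref{thm:length},
\[
C^*=\{(d\ell_\mu)_X:\mu\in C\}
\]
is therefore a closed convex cone. The image of $C\cap\Sigma$ in it is
compact and convex and misses $0$. Call $v\in T_X\T(S)$ \emph{inward}
if $d\ell_\mu(v)>0$ for all $\mu\in C\cap\Sigma$. Inward vectors exist,
by separation. They are thus dense in the cone of vectors on which
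every element of $C^*$ is nonnegative.

Let $X_t$ be a smooth path from $X$ with inward tangent $v$. We claim
that for small $t>0$,
\begin{equation}\label{eq:inward}
\ell(\mu,\rho)<c\,\ell(\mu,X_t)\qquad\text{for all }\mu\in\Sigma .
\end{equation}
There is an open neighborhood $U$ of $C\cap\Sigma$ in $\Sigma$ on which
$\frac{d}{dt}\ell(\mu,X_t)>0$ for all small $t$. This gives
\eqref{eq:inward} on $U$. On the compact set $\Sigma\setminus U$, the
upper semicontinuous function $\ell(\cdot,\rho)$ has maximum less than
$c$. This gives \eqref{eq:inward} there too.

By \eqref{eq:inward} and upper semicontinuity, each such $X_t$ lies in
$\sD_{c'}$ for some $c'\in(1,c)$. In particular $X_t\in\sD_c$, so
$d\Phi(v)\ge0$ for every inward $v$. By the bipolar theorem,
$d\Phi_X\in C^*$. Lemma \ref{lem:potential} now gives
$(d\ell_{\lambda(X)})_X=(d\ell_\mu)_X$ for some $\mu\in C$. Hence
$\lambda(X)=\mu$, by Theorem \ref{thm:length}.
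\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The map $\gr:\sN(\rho)\to\T(S)$ is continuous, and it is injective by
Lemma \ref{lem:unique}.

To prove surjectivity, fix $Y$ and a number $b>\max(1,L(Y))$. Then
$Y\in\sD_b$, and the metric $b^2g_Y$ dominates $\rho$. Let
\[
c_0=\inf\{c>1:\sD_c\ne\emptyset\}.
\]
For $c>c_0$, let $Z_c=(\lambda_c,X_c)$ be the pair given by Lemma
\ref{lem:lagrange}. By Lemma \ref{lem:realize} there are multicurves
$\gamma_n\to\lambda_c$ with
\[
\limsup\ell(\gamma_n,b^2g_Y)\ge\lim\ell(\gamma_n,\rho)
=c\,\ell(\lambda_c,X_c)\ge\ell(\lambda_c,X_c).
\]
Theorem \ref{thm:inequality} then gives a bound independent of $c$:
\begin{equation}\label{eq:bound}
\sL(g_{Z_c})\le\sL(b^2g_Y)=A\,(b^2-1-2\log b).
\end{equation}
By Lemma \ref{lem:compact}, $Z_c$ converges to some
$(\lambda,X)\in P(Y)$ along a sequence $c\downarrow c_0$. By Corollary
\ref{cor:normal}, $X\in\sD_{c_0}$. If $c_0>1$, the last assertion of
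Lemma \ref{lem:lagrange} would contradict the definition of $c_0$. So
$c_0=1$ and $X\in\sD(\rho)$. By upper semicontinuity,
\[
\ell(\lambda,\rho)\ge\limsup\ell(\lambda_c,\rho)
=\lim c\,\ell(\lambda_c,X_c)=\ell(\lambda,X).
\]
Thus $(\lambda,X)\in\sN(\rho)$, by \eqref{eq:N}.

Finally, one value of $b$ serves for all $Y$ in a compact subset of
$\T(S)$. By Theorem \ref{thm:extremal}, the pleated pairs over that
subset satisfy the bound \eqref{eq:bound}. They form a compact set,
by Lemma \ref{lem:compact} and because $\sN(\rho)$ is closed. So
$\gr|_{\sN(\rho)}$ is a proper continuous bijection, and hence a
homeomorphism.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection*{Grafting rays.}
The set $\sN(\rho)$ is invariant under scaling of the lamination. So
Theorem \ref{thm:main} gives normal coordinates on $\T(S)$ around
$\sD(\rho)$, which generalize the polar coordinates of
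\cite[\S6]{DW}.

\begin{cor}\label{cor:retract}
The set $\sD(\rho)$ is a strong deformation retract of $\T(S)$, and in
particular is contractible. Its complement is the disjoint union of the
rays $\{\gr_{t\lambda}X:t>0\}$, where $(\lambda,X)\in\sN(\rho)$ and
$\ell(\lambda,X)=1$.
\end{cor}

\begin{proof}
The homeomorphism of Theorem \ref{thm:main} takes the pairs with
$\lambda=0$ onto $\sD(\rho)$. Use it to transport the homotopy
$(\lambda,X)\mapsto(t\lambda,X)$.
\end{proof}

For example, let $\rho$ uniformize $X_0$, and let $M$ be $\HH^2$ with
distances divided by $c>1$. Then $\sD(\rho)$ consists of the surfaces
with a $c$-Lipschitz marked map to $X_0$. This is a closed ball for
Thurston's asymmetric metric. Every point outside the ball lies on
exactly one grafting ray that starts on its boundary and is directed by
a maximally stretched lamination.

\subsection*{Convexity.}
The relation between the two grafting coordinates on $P(Y)$ has the
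form of a Legendre transform.

\begin{proof}[Proof of Corollary \ref{cor:convex}]
Lemma \ref{lem:potential} shows that $\Phi_Y$ is proper and $C^1$, and
that (1) implies (3). Clearly (3) implies (2). If (2) holds, then
$d\ell_\lambda=d\ell_{\lambda(X)}$ at $X$. So $\lambda=\lambda(X)$ by
Theorem \ref{thm:length}, which is (1).

Length functions of curves are convex along Weil--Petersson geodesics
\cite{W}, and so is each $\ell_\lambda$, by continuity. By
\eqref{eq:support}, for every $X$ there is a convex function
$2\ell_{\lambda(X)}+\mathrm{const}$ that equals $\Phi_Y$ at $X$ and is
strictly smaller elsewhere. Strict convexity follows.
\end{proof}

Summing \eqref{eq:support} eliminates $\Phi_Y$ and leaves an inequality
between lengths alone. It says that $P(Y)$ is strictly cyclically
monotone for the length pairing.

\begin{cor}
Let $(\lambda_1,X_1),\dots,(\lambda_k,X_k)$ be distinct points of
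$P(Y)$, and let $\tau$ be a permutation other than the identity. Then
\[
\sum_i\ell(\lambda_i,X_{\tau(i)})<\sum_i\ell(\lambda_i,X_i).
\]
\end{cor}

\subsection*{Holonomy.}
The holonomy $\rho$ of a projective structure $\Gr_\lambda X$ is
non-elementary. Bending $\widetilde X$ along $\lambda$ gives a
$\rho$-equivariant map $\widetilde X\to\HH^3$ that is $1$-Lipschitz and
isometric on each leaf \cite{KT,D2}. Thus $(\lambda,X)\in\sN(\rho)$.

\begin{proof}[Proof of Corollary \ref{cor:holonomy}]
Write $Z=(\lambda,X)$ and $Z'=(\lambda',X')$. By Corollary
\ref{cor:normal} and the hypothesis, $X\in\sD(\rho)\subset\sD(\rho')$.
By Lemma \ref{lem:unique}, $X'$ is the unique minimizer of $\Phi_Y$ on
$\sD(\rho')$. So $\sL(g_{Z'})=\Phi_Y(X')\le\Phi_Y(X)=\sL(g_Z)$.
Equality forces $X=X'$, and hence $Z=Z'$. If the spectra agree, the
inequality holds in both directions.
\end{proof}

\begin{remark}
Complex conjugate representations have the same translation lengths. So
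two projective structures on $Y$ with complex conjugate holonomies must
coincide.
\end{remark}

\section{Energy and extremal length}\label{sec:energy}

\subsection*{Energy.}
An equivariant Lipschitz map $h:\widetilde Y\to M$ has a pull-back
metric. This is a bounded measurable field of nonnegative quadratic
forms on $Y$, which computes the length of the image of almost every
line in a parallel family \cite{KS1}. In a conformal coordinate
$z=x+iy$ we write its entries as $|h_x|^2$, $\langle h_x,h_y\rangle$,
$|h_y|^2$. The energy and Hopf differential are
\begin{gather*}
\sE(h)=\frac12\int_Y\bigl(|h_x|^2+|h_y|^2\bigr)\,dx\,dy,\\
\Hopf(h)=\tfrac14\bigl(|h_x|^2-|h_y|^2-2i\langle h_x,h_y\rangle\bigr)\,dz^2 .
\end{gather*}
The infimum of the energy is $\sE(\rho,Y)$. A minimizer is called
harmonic; such maps exist and are Lipschitz \cite{KS1,KS2}.

\subsection*{Extremal length.}
For a weighted multicurve $\mu$, the extremal length $E(\mu,Y)$ is the
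supremum of $\ell(\mu,g)^2/\area(g)$ over conformal metrics. The
differential $q_\mu$ depends continuously on $\mu\in\ML(S)$ \cite{HM},
and $E(\mu,Y)=\|q_\mu\|$ is the continuous extension of extremal length
\cite{K1}.

If $\mu$ is a weighted multicurve, then $q_\mu$ decomposes $Y$ into
horizontal cylinders whose heights are the weights. Integrating over
their closed trajectories gives
\begin{equation}\label{eq:horizontal}
\ell(\mu,\rho)\le\int_Y|h_x|\,dx\,dy,\qquad\text{where }q_\mu=dz^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:energy}]
Let $Z=(\lambda,X)$ be the pleated pair over $Y$, with $1$-Lipschitz
map $F$, and abbreviate $\ell=\ell(\lambda,X)$. Take multicurves
$\gamma_n\to\lambda$ with $\ell(\gamma_n,\rho)\to\ell$, and let
$Z_n=(\gamma_n,X_n)\in P(Y)$. We first show that
\begin{equation}\label{eq:chain}
E(\lambda,Y)\ \le\ \ell\ \le\ \sigma(\rho,Y)\ \le\ 2\sE(\rho,Y)\ \le\
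\ell+2A .
\end{equation}

By \eqref{eq:cylinders} and the Cauchy--Schwarz inequality,
$\ell(\gamma_n,g)^2\le\ell(\gamma_n,X_n)\area(g)$ for every $g$. So
$E(\gamma_n,Y)\le\ell(\gamma_n,X_n)$, and the first inequality follows
in the limit. The second is trivial if $\lambda=0$. Otherwise
\[
\sigma(\rho,Y)\ge\lim\frac{\ell(\gamma_n,\rho)^2}{E(\gamma_n,Y)}
=\frac{\ell^2}{E(\lambda,Y)}\ge\ell .
\]
The third follows from \eqref{eq:horizontal} by Cauchy--Schwarz. For
the last, the collapsing map $Y\to X_n$ has energy
$A+\frac12\ell(\gamma_n,X_n)$. Compose it with a $(1+o(1))$-Lipschitz
map $X_n\to X$ and then with $F$, and let $n\to\infty$. This proves
\eqref{eq:chain}, and with it the energy estimate.

Now let $h$ be harmonic. If $\lambda=0$, then
$\|4\Hopf(h)\|\le2\sE(h)\le2A$. Otherwise use coordinates in which
$q_\lambda=dz^2$. Applying \eqref{eq:horizontal} to $\gamma_n$ and
using dominated convergence, we get $\int|h_x|\,dx\,dy\ge\ell$. Define
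$w\ge0$ by $w^2=(|h_x|-1)^2+|h_y|^2$. By \eqref{eq:chain},
\[
\int_Y w^2\,dx\,dy=2\sE(h)-2\int_Y|h_x|\,dx\,dy+E(\lambda,Y)
\le(\ell+2A)-2\ell+\ell=2A .
\]
At almost every point, represent $h_x,h_y$ by vectors in $\R^2$ with
the given inner products. Choose a unit vector $e$ with $h_x=|h_x|e$,
and put $\xi=(h_x-e)-ih_y\in\C^2$, a vector of norm $w$. In terms of
the complex bilinear dot product,
$4\Hopf(h)=(e+\xi)\cdot(e+\xi)\,dz^2$. Hence
\[
|4\Hopf(h)-q_\lambda|\le(2w+w^2)\,|q_\lambda| .
\]
Integrating and applying Cauchy--Schwarz gives the estimate for the
Hopf differential.

It remains to show that $A$ is optimal. Fix a pants decomposition. Let
$Y_\epsilon$ have all Fenchel--Nielsen lengths equal to
$\epsilon\le\frac12$ and all twists zero, and let $\rho_\epsilon$ be
its Fuchsian action. The identity map is harmonic, so
$\sE(\rho_\epsilon,Y_\epsilon)=A$. We show that
$\sigma(\rho_\epsilon,Y_\epsilon)\to0$. Below, $C$ denotes constants
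independent of $\epsilon$ and of the multicurve.

For a weighted multicurve $\mu$, let $m$ be its total intersection
number with the pants curves, and let $s$ be the sum of the absolute
values of its Dehn--Thurston twist coordinates \cite{PH}. Representing
$\mu$ by arcs along the cuffs and seams gives
\[
\ell(\mu,Y_\epsilon)\le C\bigl(m\log(1/\epsilon)+s\epsilon\bigr)
\le C\epsilon\log(1/\epsilon)\,(m/\epsilon+s).
\]
Conformally rescale the standard collars of $Y_\epsilon$ to flat
cylinders, keeping their boundary lengths. The resulting metric $g$
consists of pants of bounded geometry and cylinders of circumference
comparable to $1$ and height comparable to $1/\epsilon$. So
$\area(g)\le C/\epsilon$ and $\ell(\mu,g)\ge m/(C\epsilon)$. Shortening
the cylinders gives a $C$-Lipschitz marked map to a fixed hyperbolic
surface, so also $\ell(\mu,g)\ge s/C$. Therefore
\[
E(\mu,Y_\epsilon)\ge C^{-1}\epsilon\,(m/\epsilon+s)^2,
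\qquad
\sigma(\rho_\epsilon,Y_\epsilon)\le C\epsilon\log^2(1/\epsilon)
\longrightarrow0 .\qedhere
\]
\end{proof}

\end{document}
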